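# The Hodge numbers of a K3-fibred Calabi–Yau threefold are at most 491

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth projective Calabi–Yau threefold with a K3 fibration satisfies $h^{1,1}\le 491$, $h^{2,1}\le 491$ and $\chi\ge -960$. All three bounds are attained. No assumption is made on the polarization, the monodromy or the singular fibres.

## 1. Introduction

A *Calabi–Yau threefold* is a smooth complex projective threefold $X$ with $K_X\sim0$ and $H^1(\mathcal O_X)=0$. A *K3 fibration* is a morphism $f\colon X\to\mathbb P^1$ whose general fibre is a K3 surface.

The toric hypersurfaces classified by Kreuzer and Skarke [KS] have Hodge numbers at most 491. It is a long-standing question whether this bound holds beyond toric geometry. We answer it for K3 fibrations.

**Theorem.** *If a Calabi–Yau threefold $X$ admits a K3 fibration, then*
$$h^{1,1}(X)\le 491,\qquad h^{2,1}(X)\le 491,\qquad \chi(X)\ge-960 .$$

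The bounds are sharp. The resolved hypersurface of degree 84 in $\mathbb P(1,1,12,28,42)$ and its mirror are K3-fibred, with Hodge numbers $(11,491)$ and $(491,11)$; see [AM, KS]. We do not prove the expected bound $\chi\le960$. The theorem gives $\chi\le 982$.

**Corollary.** *The same bounds hold if $X$ has a genus one fibration, with or without a section, over a surface that admits a $\mathbb P^1$-fibration. This includes every smooth rational base other than $\mathbb P^2$.*

Indeed, the general fibre of the composite map has trivial canonical class and a genus one fibration over $\mathbb P^1$, so it is a K3 surface.

**Previous results.**

- Doran, Harder, Novoseltsev and Thompson classified Calabi–Yau threefolds fibred by mirror quartics and computed their Hodge numbers [DHNT1]. They later treated the rank 19 lattices $M_n$, $n\ge2$ [DHNT2].
- Hunt [Hu] claimed a bound on the Euler number of fibred Calabi–Yau threefolds, but the proof has gaps [Oh, Remark 1.3].
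- Engel, Filipazzi, Greer, Mauri and Svaldi [EFGMS] proved that fibred Calabi–Yau threefolds form a bounded family. Their theorem gives no numerical bound.
- For elliptic threefolds with a section, Taylor [Ta] obtained $h^{2,1}\le491$. Kim, Vafa and Xu [KVX] argued for $h^{1,1}\le491$ using physical assumptions. Birkar and Lee proved that the base has Picard number at most 568; see [Le].

**Method.** The Hodge bundle of $f$ has degree 2. Borcherds' automorphic form $\Phi_{12}$ lets us distribute this degree among the singular fibres, and we bound the topology of each fibre by its share. The idea of evaluating $\Phi_{12}$ on families of K3 surfaces is from [BKPS]; related counts appear in [JT, EW]. Section 5 is in the spirit of the zeta function computations of [HN]. Section 6 was suggested by the doubled polygons of Alexeev and Engel [AE].

## 2. Preliminaries

### 2.1 Betti numbers

Let $S$ be a very general fibre, with Néron–Severi lattice $NS$ and transcendental lattice $T$. Let $I\subset H^2(S,\mathbb Z)$ be the monodromy-invariant sublattice, and put
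$$T'=I^\perp,\qquad \rho=\operatorname{rk} I,\qquad \tau=\operatorname{rk}T .$$
By the invariant cycle theorem, $I_{\mathbb Q}$ consists of the restrictions of rational divisor classes on $X$. So $T\subset T'$ and $\tau\le 22-\rho\le21$. A *root* is a vector of square $-2$. Since $I$ contains an ample class, $T'\cap NS$ contains no roots.

For $t\in\mathbb P^1$, let $\gamma_t$ be the local monodromy on $H^2(S)$, and put
$$r_t=\operatorname{rk}(\gamma_t-1),\quad \nu_t=\#\{\text{components of }X_t\}-1,\quad c_t=\operatorname{lct}(X,X_t),\quad \alpha_t=1-c_t .$$
We drop the subscript when discussing a single fibre $X_0$. Let $\Omega$ be the holomorphic 3-form.

**Lemma 2.1.** *After a small deformation of $X$,*
$$h^{1,1}=1+\rho+\sum\nu_t,\qquad \chi(X_t)=24-r_t+2\nu_t, \tag{1}$$
$$b_3=\sum r_t-2(22-\rho),\qquad \sum\operatorname{rk}(\gamma_t-1|NS)=2(22-\tau-\rho). \tag{2}$$

*Proof.* Small deformations are projective because $h^{2,0}=0$. They remain K3-fibred because $H^1(X,\mathcal O(S))=0$. By local Torelli, on a very general deformation no nonzero class in $H^3(X,\mathbb Q)$ is orthogonal to $\Omega$.

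Let $j$ be the inclusion of the regular values. The decomposition theorem writes $Rf_*\mathbb Q$ as $\mathbb Q\oplus j_*H^2[-2]\oplus\mathbb Q[-4]$ plus skyscraper sheaves in degrees $2,3,4$. Those in degrees 2 and 4 have dimension $\nu_t$. Those in degree 3 give classes supported on fibres, hence orthogonal to $\Omega$, so they vanish. Likewise $H^1(j_*NS_{\mathbb Q})$ is orthogonal to $\Omega$ and vanishes. Now apply the Euler–Poincaré formula to $j_*H^2$ and $j_*NS_{\mathbb Q}$. ∎

We assume (1) and (2) from now on.

### 2.2 An equivariant model

**Lemma 2.2.** *Let $t$ be a local coordinate, $t=s^m$ with $m$ sufficiently divisible, and $G=\mathbb Z/m$ the Galois group. The base change has a $G$-equivariant model $Y$ such that:*

1. *$K_Y\sim0$ and $Y_0$ is reduced.*
2. *Near the double curves, $Y$ is smooth and $Y_0$ has simple normal crossings. Elsewhere $Y_0$ has at worst Du Val singularities.*
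3. *Distinct components of $Y_0$ in one $G$-orbit are disjoint.*

*Proof.* Carry out toroidal semistable reduction [KKMS] using a subdivision of the dual complex of a log resolution of $(X,X_0)$. The result is equivariant and satisfies (3). Run the $G$-equivariant minimal model program over the base [KM].

The output is terminal, satisfies (1), and $(Y,Y_0)$ is dlt. It satisfies (3) because the program creates no new strata. Invariant divisors are $\mathbb Q$-Cartier, so each component is $\mathbb Q$-Cartier by (3). It is then Cartier, since $Y$ is Gorenstein and terminal [Ka, Lemma 5.1].

The strata of a dlt pair are normal. Thus the double curves are smooth intersections of two Cartier divisors, which gives the first half of (2). The second half follows by adjunction. ∎

We take $\gamma^m$ unipotent and put $N=\frac1m\log\gamma^m$. Simultaneous resolution of the Du Val points gives a Kulikov model. Write $(e\wedge\lambda)(v)=(v\cdot e)\lambda-(v\cdot\lambda)e$. By [FS] there are three cases.

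- **Type I.** $Y_0$ is irreducible and $N=0$.
- **Type II.** $Y_0$ is a chain with $m\ell$ elliptic double curves. Here $N=e\wedge\lambda$ with $\lambda=\ell e'$, where $e,e'$ is a basis of a primitive isotropic plane $J\subset T$.
- **Type III.** The dual complex $\Sigma$ is a sphere with $m^2\lambda^2$ triangles. Here $N=e\wedge\lambda$, where $e\in T$ is primitive isotropic and $\lambda\in T_{\mathbb Q}\cap e^\perp$.

The rational numbers $\ell$ and $\lambda^2$ do not depend on $m$.

Put $\omega=\Omega/dt$. Comparing log discrepancies gives
$$\omega=t^{-\alpha}\omega_Y,$$
where $\omega_Y$ generates the relative canonical sheaf of $Y$.

Let $d$ be the denominator of $c$. The limit of $\omega_Y$ is an eigenvector for the semisimple part of $\gamma$, with eigenvalue a primitive $d$-th root of unity. Hence $\varphi(d)\le\tau$. In type II this eigenvalue occurs on $J$, so $d\in\{1,2,3,4,6\}$. In type III it occurs on $e$, so $d\le2$. In that case $d=2$ exactly when a generator of $G$ reverses the orientation of $\Sigma$.

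### 2.3 Fibres with small $\alpha$

**Lemma 2.3.** *Suppose $0<\alpha<1/20$. Then $X_0$ is normal and has exactly one singular point that is not Du Val. Its Milnor number is at most $504\alpha$.*

*Proof.* Consider a germ $F(x,y,z)$ with threshold in $(19/20,1)$. We follow Arnold's determinator [AGV]. We use semicontinuity of the threshold, and the bound $\operatorname{lct}F\le\sum w_i$ when all monomials of $F$ have $w$-weight at least 1. The multiplicity of $F$ is 2 or 3.

*Multiplicity 3.* A smooth or nodal tangent cubic gives threshold 1. A conic with a tangent line, or a degeneration of it, gives at most $15/16$. This leaves the cubic $x^2z+y^3$. If $z^4$ occurs in $F$, we get $Q_{10}$. Otherwise the weights $(7,6,4)/18$ give at most $17/18$.

*Multiplicity 2.* Here $F=x^2+g(y,z)$ with $9/20<\operatorname{lct}g<1/2$. So the leading form of $g$ is $y^3$ or $y^3z$.

In the first case write $g=y^3+a(z)y+b(z)$. Then $\min(\frac32\operatorname{ord}a,\operatorname{ord}b)$ must be $7$, $15/2$ or $8$, giving $E_{12},E_{13},E_{14}$. In the second case the monomial $z^5$ gives $Z_{11}$, and in its absence $yz^4$ gives $Z_{12}$. If neither occurs, the weights $(5,3)/18$ give $\operatorname{lct} g\le4/9$.

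The six possibilities all satisfy $\mu\le504\alpha$:

| | $E_{12}$ | $E_{13}$ | $E_{14}$ | $Z_{11}$ | $Z_{12}$ | $Q_{10}$ |
|---|---|---|---|---|---|---|
| $\mu$ | 12 | 13 | 14 | 11 | 12 | 10 |
| $1/\alpha$ | 42 | 30 | 24 | 30 | 22 | 24 |

The fibre is reduced because $c>1/2$. Let $V$ be the normalization of a component containing such a point, and $D$ its conductor. Then $K_V+D\sim0$, and $(V,D)$ is not log canonical. Its non-klt locus is therefore connected [FiS, Theorem 1.1], so it equals that isolated point. Hence $D=0$, $X_0=V$, and all other singularities are Du Val. ∎

If $\alpha=0$, then $X_0$ is semi-log-canonical. Its singularities are Du Val, simple elliptic, cusps, normal crossings, pinch points or degenerate cusps [KSB, LR]. In this case the components of $Y_0$ are exactly the log canonical places $v$ of the base-changed pair with $v(s)=1$. So we can bound $\ell$ and $\lambda^2$ from below by counting such places as $m\to\infty$.

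**Lemma 2.4.** *Suppose $\alpha=0$ and $X_0$ is singular along a curve. Then either the type is II and $\ell\ge1/2$, or the type is III and $\lambda^2\ge1/6$. If $X_0$ is reducible, these bounds improve to $\ell\ge1$ and $\lambda^2\ge1/2$.*

*Proof.* Let $C$ be a singular curve, chosen on two components if $X_0$ is reducible. At its general point $t=xy$. The weights $(i,m-i)$ give $m-1$ places, which are identified in pairs if monodromy along $C$ exchanges the branches. This excludes type I and settles type II.

In type III, the places with centre contained in $C$ form a nonempty open subset of $\Sigma$. If $C$ had only double normal crossings and pinch points, this subset would be one-dimensional. So $C$ contains a degenerate cusp
$$t=xyz+x^i+y^j,\qquad 2\le i\le j\le\infty,\quad (i,j)\ne(2,2),$$
where terms with infinite exponent are omitted. If the germ is reducible, then $j=\infty$.

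Put $\theta=1-1/i-1/j$. Positive weights $w\in\frac1m\mathbb Z^3$ with $w_1+w_2+w_3=\min(1,iw_1,jw_2)$ define log canonical places. They fill three triangles, of normalized areas $\theta^2$, $\theta/i$ and $\theta/j$. These areas sum to $\theta$. Thus $\lambda^2\ge\theta\ge1/6$, and $\theta\ge1/2$ if $j=\infty$. ∎

## 3. Distributing the degree of the Hodge bundle

### 3.1 Borcherds' form

Let $L=II_{2,26}$. We use the following facts [Bo, CS].

The form $\Phi_{12}$ is a holomorphic function on the cone over the period domain of $L$, homogeneous of degree $-12$. It transforms by $\det$ under $O^+(L)$. Its divisor is the reduced sum of the hyperplanes orthogonal to roots.

For primitive isotropic $e$ we have $e^\perp/e\cong II_{1,25}$. Each Weyl chamber of this lattice has an isotropic Weyl vector $\varpi$, with $\varpi\cdot\delta=1$ for all simple roots $\delta$. In tube coordinates,
$$\Phi_{12}(Z)=\sum_{w}\det(w)\,\Delta(w\varpi\cdot Z), \tag{3}$$
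where $w$ runs over the Weyl group and $\Delta$ is the discriminant cusp form.

If $u\in II_{1,25}$ is primitive isotropic in the closed positive cone, and the Niemeier lattice $u^\perp/u$ has Coxeter number $h$, then $\varpi\cdot u\ge h$.

Finally, every even lattice of signature $(2,*)$ and rank at most 25 embeds in $L$, not necessarily primitively. Indeed it embeds in $L_{\mathbb Q}$ by Hasse–Minkowski, and every maximal even lattice in $L_{\mathbb Q}$ is isometric to $L$.

### 3.2 Budgets

Let $M$ be $T$ or $T'$, and choose an embedding $\iota\colon M\to L$. Let $R$ be the finite root system of $L$ orthogonal to $\iota(T)$. Put
$$\Psi(z)=\frac{\Phi_{12}(z)}{\prod_{\delta\in R^+}(\delta\cdot z)},\qquad k=12+\frac{|R|}2 .$$
This function is holomorphic and homogeneous of degree $-k$. Since $T$ is the very general transcendental lattice, $\Psi(\iota\omega)$ is not identically zero.

Let $\Gamma$ be the monodromy group. A subgroup $\Gamma'$ of finite index $b$ extends to $L$, acting trivially on $\iota(M)^\perp$. It permutes $R$, so it preserves $\Psi^2$. Thus
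$$\prod_{g\in\Gamma'\backslash\Gamma}\Psi(\iota g\omega)^2\cdot\omega^{\otimes 2kb}$$
is a nonzero section of $(f_*\omega_{X/\mathbb P^1})^{2kb}=\mathcal O(4kb)$ over the regular values. Lemma 3.1 below shows that it extends to $\mathbb P^1$. Write $2kb\,\beta_t$ for its order at $t$. Then
$$\sum_t\beta_t=2,\qquad \xi_t:=\beta_t-\alpha_t\ge0. \tag{4}$$
We call $(\beta_t)$ the *budget* defined by $\iota$.

The number $k\beta_t$ is the average of the orders of the functions $\Psi(\iota g\omega)$. All the embeddings $\iota g$ have the same $R$, and our estimates apply to each of them. We therefore suppress $\iota$ and $g$.

In types II and III, write $N=e\wedge\lambda$ with $\lambda$ in the closed positive cone. We may take $e$ primitive in $L$: dividing $e$ by a positive integer multiplies $\lambda$ by it, and this only strengthens the estimates. Let $\varpi$ be the Weyl vector of any chamber whose closure contains $\lambda$. In type I, read $\varpi\cdot\lambda$ as 0.

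**Lemma 3.1.** *We have $k\xi\ge\varpi\cdot\lambda$. If the Du Val points of $X_0$ have total Milnor number $\mu'$ and their vanishing cycles lie in $M$, then $k\xi\ge\varpi\cdot\lambda+\mu'/2$.*

*Proof.* Homogeneity gives $\Psi(\omega)=t^{k\alpha}\Psi(\omega_Y)$. In type I, $\omega_Y$ converges to a point of the cone.

In the other types, the nilpotent orbit theorem gives tube coordinates
$$Z=\frac{\log t}{2\pi i}\lambda+Z_0(s),$$
with $Z_0$ holomorphic and $\omega_Y\cdot e$ a unit. Since $w\varpi\cdot\lambda\ge\varpi\cdot\lambda$, formula (3) gives $\Phi_{12}=O(|t|^{\varpi\cdot\lambda})$. This estimate is uniform when $Z_0$ varies in a small ball.

For a root $\delta$ orthogonal to $e$ and $\lambda$, the corresponding linear form depends only on $Z_0$. By Cauchy's estimates, the bound survives division by finitely many distinct such forms. Dividing by those from $R^+$ proves the first assertion.

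For the second, divide also by the positive roots of the Du Val Milnor lattices. They are killed by $N$, and they are not in $R$ because $T'\cap NS$ has no roots. A Du Val point with Milnor number $\mu$ and Coxeter number $h$ has $\mu h/2$ positive roots. Their periods are $O(|t|^{1/h})$ by quasi-homogeneity. So each such point adds at least $\mu/2$ to the order. ∎

Let $R\ne\emptyset$ have $n$ roots, and components with ranks $n_i$ and Coxeter numbers $h_i$. If $R$ embeds in a Niemeier lattice with Coxeter number $h$, then $h\ge\max h_i$, and so
$$k/h\le a:=12/\max h_i+\tfrac12\min(\operatorname{rk}R,24). \tag{5}$$
In type II this applies to the Niemeier lattice of $\lambda$, and $\varpi\cdot\lambda\ge h\ell$. Hence $\ell\le a\xi$.

In type III, $\varpi$ pairs to at least 1 with each simple root of $R$. So its projection to the span of $R$ is at least as long as the Weyl vector of $R$, whose squared length is $\frac1{12}\sum h_i(h_i+1)n_i$. Since $\varpi^2=0$, this number is at most $(\varpi\cdot\lambda)^2/\lambda^2$. Hence $\lambda^2\le C\xi^2$, where
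$$C=\frac{3(24+n)^2}{\sum h_i(h_i+1)n_i}\le\frac{3\operatorname{rk}R\,(24+n)^2}{n(n+\operatorname{rk}R)} . \tag{6}$$
The last step is Cauchy–Schwarz. Note that $\operatorname{rk}R\le25$ in type III.

Since $\operatorname{rk}T'\le21$, we can embed $T'\oplus D_4(-1)$ in $L$. We call the resulting budget, with $M=T'$, *standard*.

**Proposition 3.2.**

1. *The standard budget satisfies $\ell\le14\xi$ in type II and $\lambda^2\le100\xi^2$ in type III.*
2. *If $\tau\ge12$, it satisfies $k\le252$, $\ell\le10\xi$ and $\lambda^2\le81\xi^2$.*
3. *If some fibre has type II, there are numbers $\beta_t$ satisfying (4) with $\ell\le12\xi$ and $\lambda^2\le100\xi^2$.*

*Proof.* We have $\operatorname{rk}R\le28-\tau$ and $\max h_i\ge6$. So (5) gives the bounds on $\ell$ in (1) and (2).

Since $R\supset D_4$, the first denominator in (6) is at least $3n+96$. Use this for $n\le72$, and the second bound in (6) for $n\ge72$, to get $C\le100$. If $\operatorname{rk}R\le16$, splitting at $n=48$ gives $C\le81$. In that case all $h_i\le30$, so $n\le480$ and $k\le252$.

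For (3), note that $\tau\ge4$. If $\tau\ge8$, the standard budget works. If $5\le\tau\le7$, embed $T\oplus E_8(-1)$ in $L$; then $a\le12/30+23/2<12$.

If $\tau=4$, then $T$ has an isotropic plane and so embeds in $U\oplus U$, where $U$ is the hyperbolic plane. Repeat the construction with the weight 12 form $\Delta(z_1)\Delta(z_2)$ in place of $\Psi$. For $\lambda=(\lambda_1,\lambda_2)\in U_{\mathbb Q}$ we get $12\xi\ge\lambda_1+\lambda_2$. Thus $\ell\le12\xi$ and $\lambda^2=2\lambda_1\lambda_2\le72\xi^2$. ∎

**Proposition 3.3.** *Suppose $\alpha=0$, the singularities of $X_0$ are isolated, and their vanishing cycles lie in $M$. Then $r\le2k\beta$.*

*Proof.* The rank $r$ is at most the total Milnor number. By Lemma 3.1, it suffices to show that the points that are not Du Val have total Milnor number at most $2\varpi\cdot\lambda$. By [Um], these points are either all simple elliptic or a single cusp.

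*Simple elliptic points.* The vanishing lattice is negative semidefinite, so the type is not III. The germs $\tilde E_6,\tilde E_7,\tilde E_8$ are quasi-homogeneous of degrees $d_i=3,4,6$. The multiples of their weight vectors give about $m/d_i$ log canonical places. So the type is II and $\ell\ge\sum1/d_i$.

The plane $J$ lies in the radical of the vanishing lattice. Hence the Niemeier lattice contains $E_6$, $E_7$ or $E_8$ respectively, and $h\ge12$, $18$ or $30$. The contribution of the point to $2h\ell$ is then at least $8$, $9$ or $10$, which is its Milnor number.

*A cusp $T_{p_1,p_2,p_3}$.* Gabrielov's distinguished basis [Ga] consists of three arms $\delta_{i,j}$, $1\le j<p_i$, and two central roots $\delta_0$ and $\delta_0+e$, with $e$ in the radical. The monodromy is the product of the Coxeter elements of the arms and the transvection $\exp(\pm e\wedge\delta_0)$. Taking a power averages $\delta_0$ over those Coxeter elements. So, after fixing the sign of $e$, we have $N=e\wedge\lambda$ with
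$$\lambda=\delta_0+\sum_{i,j}(1-j/p_i)\,\delta_{i,j}.$$
Here $\lambda\cdot\delta_{i,j}=0$ and $\lambda\cdot\delta_0=\lambda^2>0$. We may therefore choose the chamber so that all these roots are positive. Then
$$2\varpi\cdot\lambda\ge 2+\sum(p_i-1)=p_1+p_2+p_3-1,$$
which is the Milnor number. ∎

## 4. The bounds on $h^{2,1}$ and $\chi$

**Case $\tau\ge12$.** Use the standard budget. We claim that every fibre satisfies $r\le504\beta$. Recall that $r\le21$.

- If $\beta\ge1/24$, the claim is immediate. This covers $\alpha\ge1/20$. By Lemma 2.4 and Proposition 3.2(2), it also covers non-isolated singularities with $\alpha=0$.
- If $0<\alpha<1/20$, Lemmas 2.3 and 3.1 give $r\le504\alpha+2k\xi\le504\beta$.
- The remaining fibres are covered by Proposition 3.3.

Hence $\sum r_t\le1008$. By (1) and (2),
$$\chi(X)=48+\sum(2\nu_t-r_t)\ge-960,\qquad 2h^{2,1}+2\le1008-24 .$$
So $h^{2,1}\le491$.

**Case $\tau\le11$.** We first find an embedding of $T$ with $|R|\le308$.

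Start with any embedding, and let $K$ be the orthogonal complement with its sign reversed. Its rank $\kappa$ lies between 17 and 26, and its discriminant group has a minimal generating set of size $l\le11$. Every lattice in the genus of $K$ also occurs as a complement, by gluing. By Siegel's theorem [Si], the weighted average number of roots in this genus is
$$\frac{(2\pi)^{\kappa/2}}{\Gamma(\kappa/2)}\cdot\frac{\mathfrak S}{\sqrt{\det K}},$$
where $\mathfrak S$ is the singular series. The first factor is less than 433.9 for $\kappa\ge17$.

Quadratic Gauss sums of $K$ modulo $q$ have absolute value at most $q^{(\kappa+l)/2}$. Therefore
$$\mathfrak S\le\sum_q\varphi(q)q^{-s}=\zeta(s-1)/\zeta(s),\qquad s=(\kappa-l)/2 .$$
If $l=1$, then $s\ge8$ and $\det K\ge2$. If $l\ge2$, then $s\ge3$ and $\det K\ge4$. In both cases the second factor is less than $0.711$. If $l=0$, then $\kappa=24$ and the average is below 100. So some embedding has $|R|\le308$, that is, $k\le166$. Let $\beta$ be its budget.

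Put $r'_t=\operatorname{rk}(\gamma_t-1|T)\le\tau$. By (2), $b_3=\sum r'_t-2\tau$. Divide the singular fibres into three classes.

- **(a)** Those with $\gamma_t$ nontrivial on $NS$. By (2) there are at most $2(21-\tau)$ of them.
- **(b)** The others with $\alpha=0$ and isolated singularities. Their vanishing cycles lie in $T$, by the local invariant cycle theorem. So $r'\le2k\beta$.
- **(c)** The rest. Either Lemma 2.4 applies, or $\alpha\ge1/30$ because $\varphi(d)\le11$.

Suppose $|R|\ge24$. Then (5) and (6) give $a\le(40-\tau)/2$ and $C\le150$. So fibres in (c) have $1/\beta\le\max(30,40-\tau)$, whence $r'\le330\beta$. Classes (b) and (c) together contribute at most $2\cdot332=664$.

Suppose $|R|<24$. Then class (b) contributes at most $4k<96$. For the *standard* budget, every fibre in (c) has share at least $1/30$. So there are at most 60 of them, and they contribute at most 660.

In both situations $b_3\le756+2\tau(20-\tau)\le956$. Thus $h^{2,1}\le477$ and $\chi>-960$. ∎

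## 5. The Euler number of a fibre

For a variety $W$ with an action of a finite cyclic group $G$, define
$$\psi(W)=\int_W|Gy|^{-2}\,d\chi(y)=\frac1{|G|^2}\sum_{g,h\in G}\chi(W^{\langle g,h\rangle}).$$
By the Lefschetz formula this is an average of traces on $H_c^*(W,\mathbb Q)$, or equally on $H^*(W,\mathbb Q)$. So $\psi$ extends to an additive function on rational representations, and $\psi\le\dim$. An orbit of size $j$ has $\psi=1/j$. Möbius inversion then gives
$$\psi_d:=\psi(\mathbb Q(\zeta_d))=\frac1d\prod_{q\mid d,\ q\text{ prime}}(1-q).$$
Put $D_d=24-\varphi(d)+\psi_d\le24$.

In type III, an element of $G$ that preserves a simplex of $\Sigma$ fixes it pointwise, by Lemma 2.2(3). If some element acts on $\Sigma$ as a reflection, its fixed circle is therefore a cycle of edges. This circle is unique because $G$ is cyclic. We call it the *equator* and write $mp$ for its number of edges. If there is no reflection, put $p=0$.

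**Proposition 5.1.** *The Euler number $\chi(X_0)$ is bounded as follows.*

| Fibre | Upper bound |
|---|---|
| Type I | $D_d/c$ |
| Type II | $24/c+3\ell/c^2$ |
| Type II, $c=1/6$ | $124+60\ell$ |
| Type III, $c=1$ | $24+\lambda^2$ |
| Type III, $c=1/2$ | $48+6p+2\lambda^2$ |

We use stringy Euler numbers [Ba]. Consider a klt pair, with negative coefficients allowed, and a log resolution $\pi$ with divisors $E_j$ of log discrepancies $a_j$. The function
$$\varepsilon(z)=\sum_{\mathcal J}\chi\big(E_{\mathcal J}^\circ\cap\pi^{-1}z\big)\prod_{j\in\mathcal J}a_j^{-1}$$
does not depend on $\pi$. Its Euler integral is unchanged by crepant modifications.

The pair $(X,0)$ is crepant birational to the quotient of $(Y,(1-mc)Y_0)$ by $G$. For $y\in Y_0$, write $\varepsilon(y)$ for the value at its image in this quotient. Since $X$ is smooth,
$$\chi(X_0)=\int_{Y_0/G}\varepsilon\,d\chi. \tag{7}$$
At a normal crossing point with $j$ branches the quotient is toric, and
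$$\varepsilon(y)=|G_y|/(mc)^j. \tag{8}$$
The Du Val points need a separate estimate.

**Lemma 5.2.** *Let $(Y,y)$ be a smoothing, with parameter $s$, of a Du Val germ $Y_0$ of Milnor number $\mu$. Let a cyclic group $G_y$ act on it, multiplying $s$ by a faithful character. For $a>0$, the quotient of $(Y,(1-a)Y_0)$ satisfies $\varepsilon(y)\le|G_y|(1+\mu)/a$.*

*Proof.* We induct on $\mu$; the case $\mu=0$ is (8). The statement is unaffected by a ramified base change, which multiplies $a$ and $|G_y|$ by the same number.

The action on $Y_0$ lifts to a linear action on its smooth cover $\mathbb C^2$, so it commutes with scaling. By equivariant versality,
$$Y=\Big\{F+\sum b_i(s)\phi_i=0\Big\},$$
where $F$ is quasi-homogeneous with weights $w$, the parameters $b_i$ have weights $d_i>0$, and $G_y$ respects the grading. After base change, $\kappa=\min(\operatorname{ord}b_i)/d_i$ is a positive integer.

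Blow up with weights $(\kappa w,1)$. The exceptional divisor has multiplicity one and log discrepancy $a'>a$. It is the union of an affine surface $E$ and a curve $C$ at infinity.

The surface $E$ is a noncentral fibre of the semiuniversal deformation. Its singularities are Du Val, with Milnor numbers $\mu_j<\mu$, and $E$ is homotopy equivalent to a bouquet of $\mu-\sum\mu_j$ two-spheres. By induction and (8), its contribution to $\varepsilon(y)$ is at most
$$\frac{|G_y|}{a'}\Big(\psi(E)+\sum\mu_j\Big)\le\frac{|G_y|(1+\mu)}{a'} .$$

Along $C$, the quotient is a normal crossing pair with log discrepancies $a,a'$, divided by a stabilizer for the action of $G_y\times\mathbb C^*$ on $\{F=0\}\setminus0$. These data do not involve the $b_i$. So we may compute the contribution of $C$ from the same blow-up of the trivial family.

Resolving $Y_0$ shows that the trivial family has $\varepsilon=|G_y|\psi_0/a$, where $\psi_0\le1+\mu$ is the value of $\psi$ on the exceptional tree. Its surface $E$ is the cone $\{F=0\}$. The vertex contributes $|G_y|\psi_0/a'$, and the rest of the cone contributes zero because of the $\mathbb C^*$-action. Hence $C$ contributes
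$$|G_y|\,\psi_0\,(1/a-1/a').$$
Adding the contributions of $E$ and $C$ proves the lemma. ∎

*Proof of Proposition 5.1.* Let $Y^{[j]}$ be the set of points on exactly $j$ components. Let $\mu$ be the total Milnor number of the Du Val points of $Y_0$. Formulas (7), (8) and Lemma 5.2 give
$$\chi(X_0)\le\frac{\psi(Y^{[1]})+\mu}{c}+\frac{\psi(Y^{[2]})}{mc^2}+\frac{\psi(Y^{[3]})}{m^2c^3}. \tag{9}$$

*First term.* The Du Val vanishing cycles span a negative definite subspace $V\subset H^2(S,\mathbb Q)$ of dimension $\mu$, killed by $N$. At double and triple points the Milnor fibres are tori, and stabilizers act trivially on their cohomology. The nearby cycle spectral sequence therefore gives
$$[H_c^*(Y^{[1]})]=[H^*(S)/V]$$
as virtual representations of the semisimple part of $\gamma$.

The right side is a true representation of dimension $24-\mu$, and it contains $\mathbb Q(\zeta_d)$. So the first numerator in (9) is at most $D_d$. In type II with $d=6$, it contains two copies of $\mathbb Q(\zeta_6)$, coming from $J$ and $H^2/J^\perp$. The first term is then at most $6(20+2/3)=124$.

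*Type II.* A $G$-invariant double curve $E$ contributes $2-\psi(H^1(E))\le3$ to $\psi(Y^{[2]})$. If $d=6$, taking the residue of $\omega_Y$ shows $H^1(E)=\mathbb Q(\zeta_6)$, so the contribution is $5/3$. A double curve in an orbit of size $j\ge2$ contributes at most $3/j^2$. There are $m\ell$ double curves, which gives both bounds.

*Type III.* An open double curve is a copy of $\mathbb C^*$. It contributes zero unless its stabilizer exchanges its ends, which happens exactly for edges of the equator. It then contributes at most $2-2/4=3/2$.

If $c=1$, there is no equator and each triple point contributes at most 1. If $c=1/2$, no triple point is fixed by $G$, so each contributes at most $1/4$. Substituting in (9) gives the last two bounds. ∎

*Example.* Without Du Val points, (9) is an equality. For the mirror quartic fibre whose nontrivial eigenvalues are $-1,\pm i$, it gives $\chi=4(21-\frac12-\frac14)=81$. By (1) this means 31 components, as found by explicit resolution in [DHNT1].

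## 6. The length of the equator

The invariant $p$ is not controlled by Section 3. The idea of this section is that a long equator forces $\Sigma$ to be thin, and a thin sphere carries an isotropic class that pairs weakly with $\lambda$.

**Proposition 6.1.** *For the standard budget, $p\le45\xi$.*

*Proof.* Let $\sigma\in G$ act as a reflection, and let $\mathbb D\subset\Sigma$ be a closed hemisphere. Put $\Lambda=m\lambda$. Then $\mathbb D$ has $A=\Lambda^2/2$ triangles and $P=mp$ boundary edges.

If $P^2\le40A$, then $p^2\le20\lambda^2\le2000\xi^2$ and we are done. Assume $P^2>40A$. We will find $u\in T'$ and $w>0$ with
$$u^2=u\cdot e=0,\qquad|\Lambda\cdot u|=2w,\qquad4w^2<A,\qquad P\le1.45\,A/w. \tag{10}$$

Recall that $\Sigma$ has an integral affine structure, singular only at vertices [EF]. Its triangles are unimodular. At a component $V$ with double curves $D_i$, the edge vectors satisfy $e_{i-1}+e_{i+1}=-(D_i^2)e_i$.

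**Step 1. We may assume that at each boundary vertex, the tangent cone of $\mathbb D$ is a half-plane or a strictly convex union of at most four unimodular cones.**

Double $m$ and subdivide each triangle into four. The new components are toric, so the boundary is straight at the new equatorial vertices. Every non-equatorial edge from an old equatorial vertex now ends off the equator.

Let $V$ be an old equatorial component, with anticanonical cycle $D$. Run the $\langle\sigma\rangle$-equivariant minimal model program on $V$, ending with a Mori fibre space $(V',D')$. Curves are contracted to smooth points of the surface lying on the boundary. So the map factors as $V\to V''\to V'$, where the first map contracts the exceptional curves outside $D$ and the second is a sequence of corner blow-downs.

The cycle $D'$ has at most six components:

- If $V'$ has invariant Picard rank one, each orbit of components is ample, so it is connected and meets every component. Orbits have at most two elements, so $D'$ has at most four components.
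- If $V'$ is a conic bundle, $D'$ has at most two horizontal components. The others lie in at most two fibres, each with at most two components.

The rays of $D'$ and the two $\sigma$-fixed rays therefore cut each half of the fan of $V''$ into at most four unimodular cones.

The map $V\to V''$ successively contracts orbits of disjoint curves, each meeting $D$ once. Flop those that meet non-equatorial double curves into the adjacent components. These are the usual elementary modifications, and Du Val points do not obstruct them. The contraction extends to the threefold by Artin's criterion [Ar], its image has local equation $xy=s\,h(z,s)$, and the flop exchanges the blow-ups of the two branches.

The flops are $\sigma$-equivariant. They preserve the general fibre, $A$, $P$, and the properties in Lemma 2.2 for $\langle\sigma\rangle$. We no longer need $Y$ to be projective. After the flops, the tangent cone at $V$ is that of $V''$.

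Finally, the chain of non-equatorial double curves on one side of $V$ is disjoint from its image under $\sigma$. By the Hodge index theorem it is negative semidefinite. This means that the cone is convex.

**Step 2. A ruling of small area.**

Choose toric models for the resolved interior components. They split the interior singularities of $\mathbb D$ into focus–focus points [EF]. Cut off the corners of $\mathbb D$ slightly, according to the minimal resolutions of the corresponding toric singularities. The result is the base of a closed almost toric 4-manifold $W$, which is rational [LS].

As the cuts shrink, the symplectic class tends to a class $\eta$ with
$$\eta^2=A,\qquad c_1\cdot\eta=P,\qquad \eta\cdot E=0$$
for every exceptional curve $E$ over a corner. By Step 1, the corner singularities have embedding dimension at most 5. That dimension equals $3+\sum(-E^2-2)$, so $E^2\ge-4$.

We claim there is an integral class $F$ with $F^2=0$ such that $w=\eta\cdot F$ is positive and
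$$wP\le3A,\qquad wP\le A+2w^2. \tag{11}$$
It suffices to prove this before passing to the limit, because only finitely many isotropic classes have bounded area.

The case $W=\mathbb{CP}^2$ is excluded by $P^2>40A$. For $S^2\times S^2$, take the smaller ruling. Otherwise there is a reduced basis [LL, KK]:
$$c_1=3H-\sum E_i,\quad \eta=b_0H-\sum b_iE_i,\quad b_1\ge b_2\ge\dots\ge0,\quad b_0\ge b_1+b_2+b_3,$$
where missing $b_i$ are taken to be zero. Put $F=H-E_1$, so $w=b_0-b_1$. Then
$$A+2w^2-wP=\sum_{i\ge2}b_i(w-b_i)\ge0 .$$
For $\theta=\max(b_3,w/3)$, the class $\eta-\theta c_1$ is a nonnegative combination of $H-E_1-E_2$ and the $E_i$. Pairing with $\eta$ gives $A\ge\theta P$. This proves (11).

From (11) and $P^2>40A$ we get $w^2<9A/40$. This gives the two inequalities in (10). Moreover, Cauchy–Schwarz in the negative definite space $\eta^\perp$ gives $(F\cdot E)^2\le4w^2/A<1$. Hence $F\cdot E=0$ for every corner curve $E$.

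**Step 3. Transfer to the K3 surface.**

The Clemens map $S\to\Sigma$ is a torus bundle away from the vertices, with fibre class $e$. We use the following description from [EF, Proposition 3.14 and its proof]. Over the interior of $\mathbb D$, the manifolds $S$ and $W$ are diffeomorphic, compatibly with the torus bundles. Over a boundary edge, $W$ is obtained by collapsing the vanishing circles of the double curve. The monodromy $\Theta=\gamma^m$ is the identity over the vertices, and elsewhere translates each torus by the position vector modulo $\mathbb Z^2$.

Since $F\cdot E=0$ for all corner curves, $F$ is represented by a surface avoiding the regions over the equatorial vertices. Make it transverse to the boundary divisor. It lifts to a surface $\hat F\subset S$ over $\mathbb D$, bounded by vanishing circles.

Each equatorial double curve has a $\sigma$-fixed point. Near it, $s=xy$ and $\sigma$ acts diagonally in coordinates $(x,y,z)$. Move each boundary circle of $\hat F$ into the annulus $\{z=0,\ xy=s\}$, inside a small invariant ball $B$ around this point.

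Choose the monodromy flow to be $\sigma$-invariant and to rotate these annuli. Composing $\sigma$ with transport back to $S$ gives a diffeomorphism $\sigma'$ of $S$. It covers the reflection, commutes with $\Theta$, sends $e$ to $-e$, and rotates each boundary circle. Hence
$$u=[\hat F-\sigma'\hat F]\in H_2(S,\mathbb Z)$$
is defined. We check its properties in turn.

*We have $u^2=u\cdot e=0$.* Push the boundary circles along their annuli. The two halves lie over opposite hemispheres, so $u^2=2F^2=0$. Also $u\cdot e=0$, because the torus fibre is null-homologous in $W$.

*We have $|\Lambda\cdot u|=2w$.* Deform $\hat F$ to a union of cylinders over paths, pieces of fibres, and pieces over the interior vertices. Only the cylinders contribute to its area as the vertex regions shrink. Consider a cylinder with circle class $v$ over a path $x$. The translation $\Theta$ sweeps it across the torus $\int\det(v,dx)$ times, and this integral is its symplectic area. Summing gives $[\Theta\hat F-\hat F]=\pm we$. Since $\sigma'e=-e$, we get $\Theta u-u=\pm2we$.

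*We have $u\in T'$.* In $(Y\setminus Y_0)/\langle\sigma\rangle$, transport sweeps $\hat F$ to $\sigma'\hat F$. So $u$ is homologous there to the sum of the tori swept out by the boundary circles. Each such torus lies in some $(B\setminus Y_0)/\langle\sigma\rangle$. A divisor on $X$ has zero rational class on this set, because the closure of its pullback in the smooth ball $B$ is principal. Thus $u\perp I$.

This proves (10).

**Step 4. Conclusion.**

Regard $u$ as an isotropic vector in $II_{1,25}$, with sign chosen so that $\Lambda\cdot u=2w$. For $\delta\in R$, Cauchy–Schwarz in $\Lambda^\perp$ gives
$$(u\cdot\delta)^2\le2(\Lambda\cdot u)^2/\Lambda^2=4w^2/A<1.$$
So $R$ is orthogonal to $u$ and embeds in its Niemeier lattice. By (5), $\varpi\cdot u\ge k/14$.

Since $\varpi$ and $u$ are both isotropic, Cauchy–Schwarz also gives $(\varpi\cdot u)\Lambda^2\le2(\varpi\cdot\Lambda)(u\cdot\Lambda)$. With Lemma 3.1 and (10), we obtain
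$$m\xi\ge\frac{\varpi\cdot\Lambda}{k}\ge\frac{A}{28w}\ge\frac P{41}.$$
Hence $p\le41\xi$ in this case. ∎

## 7. The bound on $h^{1,1}$

By (1), we must prove
$$\sum2\nu_t\le2(490-\rho). \tag{12}$$
Since $r\le22-\rho$, each fibre satisfies $2\nu\le\chi(X_0)-2-\rho$. Recall that $1\le\rho\le20$.

If there is a type II fibre with $c=1/6$ and no type III fibre with $c=1/2$, use the numbers $\beta_t$ of Proposition 3.2(3). Otherwise use the standard budget. In the latter case, any type II fibre with $c=1/6$ has $\beta\le3/2$, because another fibre has $\alpha=1/2$.

By Lemmas 2.3 and 2.4, a reducible fibre satisfies one of the following:

- $\alpha\ge1/20$;
- $\alpha=0$, the type is II or III, and $\beta\ge1/15$.

We now use Proposition 5.1 to test each reducible fibre against the inequality
$$2\nu\le(478-\rho)\beta. \tag{13}$$

**Type I.** Here $c\le19/20$, and (13) follows from $D_d/c+478c\le480$. For $1/18\le c\le19/20$ this holds by convexity, even with 24 in place of $D_d$.

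If $c<1/18$, the condition $\varphi(d)\le20$ forces $c=1/d$ with $19\le d\le66$. Then
$$D_d/c=d\,(24-\varphi(d))+\prod_{q\mid d}(1-q).$$
This equals 492 for $d=42$, equals 472 for $d=30$ and $d=60$, and is at most 434 otherwise. So (13) holds, with two possible exceptions:
$$c=1/30:\ \ 2\nu\le470-\rho,\qquad\qquad c=1/42:\ \ 2\nu\le490-\rho .$$

**Types II and III with $c=1$.** We have $2\nu\le21+42\beta$ and $2\nu\le21+100\beta^2$ respectively. Both imply (13) for $1/15\le\beta\le2$.

In the remaining cases our bound on $2\nu$ is convex in $\beta$. It satisfies (13) at $\beta=\alpha$, by the first computation for type I. So we need only check the largest value of $\beta$.

**Type II with $1/4\le c<1$.** At $\beta=2$ the bound is
$$24/c+42(1+c)/c^2-2-\rho\le934-\rho,$$
so (13) holds.

**Type III with $c=1/2$.** By Proposition 6.1, $2\nu\le46-\rho+270\xi+200\xi^2$. At $\beta=2$ this equals $901-\rho$, so (13) holds.

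**Type II with $c=1/6$.** Here $2\nu\le122-\rho+60\ell$. Using $\ell\le14\xi$, the value at $\beta=3/2$ is $682-\rho$. So (13) holds for $\beta\le3/2$.

If $\beta>3/2$, our choice of budget gives $\ell\le12\xi$, and the value at $\beta=2$ is $962-\rho$. Since $\tau\ge4$, we have $\rho\le18$, so $962-\rho\le2(490-\rho)$. Thus $2\nu\le(490-\rho)\beta$.

**Summation.** Every fibre with $c\ne1/42$ satisfies $2\nu\le(490-\rho)\beta$. If no fibre has $c=1/42$, then (12) follows from $\sum\beta_t=2$. At most two fibres have $c=1/42$.

Suppose there are two. The other fibres have total share at most $1/21$, so they are irreducible, and (12) holds.

Suppose there is exactly one. The other fibres have total share at most $43/42$. If none has $c=1/30$, then by (13) they contribute at most
$$\tfrac{43}{42}(478-\rho)<490-\rho,$$
and (12) holds.

If one has $c=1/30$, the remaining fibres have total share at most $2/35$. At most one of them is reducible, and it has type I with $0<\alpha\le2/35$. Then $d\ge18$, so $\varphi(d)\ge6$ and $D_d\le19$. This gives $2\nu\le19\cdot\frac{35}{33}-3<20$. The total is less than
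$$(490-\rho)+(470-\rho)+20=2(490-\rho).$$

So (12) holds in all cases, and $h^{1,1}(X)\le491$. Together with Section 4, this proves the theorem. ∎
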